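\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Fsr}{(F_{\mathrm{sr}})}

\begin{document}

\title{Golod--Shafarevich groups, elementary matrices and fixed points in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. Ershov proved that every Golod--Shafarevich group has an infinite quotient with property (T). We prove a Banach space version of his theorem: every Golod--Shafarevich group has an infinite, residually finite quotient whose affine isometric actions on superreflexive Banach spaces all have fixed points. As an application, the finite $p$-quotients of every Golod--Shafarevich group include a family of super-expanders. The proof rests on a new structure theorem: for every $n \geq 3$, a finite index subgroup of a Golod--Shafarevich group maps onto a finite index subgroup of $\EL_n(A)$, for some infinite dimensional graded algebra $A$.

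\section{Introduction}

In \cite{GS}, Golod and Shafarevich showed that a group with few relators, counted according to their depth, is infinite. We start by recalling their condition.

\begin{definition}
Fix a prime $p$. A group (abstract or pro-$p$) is Golod--Shafarevich if it has a presentation $\langle X \mid \cR \rangle$, with $X$ finite, such that
$$1 - \vert X \vert t + \sum_{r \in \cR} t^{\deg (r)} < 0$$
for some $0<t<1$. Here $\deg$ is the degree in the Zassenhaus $p$-filtration.
\end{definition}

Allowing a different value of $t$ for each generator gives the larger class of generalized Golod--Shafarevich groups, which we recall in section \ref{background section}.

Ershov \cite{Er08} discovered that a Golod--Shafarevich group can have property (T). Lubotzky then conjectured that every Golod--Shafarevich group has an infinite quotient with property (T), and Ershov proved this in \cite{Er11}. It follows that these groups are non-amenable. See \cite{Er12} for a survey.

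For countable groups, property (T) is the fixed point property for affine isometric actions on Hilbert spaces. We consider a much stronger property, whose study began in \cite{BFGM}.

\begin{definition}
A group has property $\Fsr$ if each of its affine isometric actions on a superreflexive Banach space has a fixed point.
\end{definition}

This property holds for higher rank lattices such as $\operatorname{SL}_3(\F_p[t])$ and $\operatorname{SL}_4(\mathbb{Z})$ \cite{Laf,Op1}. It fails for every infinite hyperbolic group, whether or not it has property (T) (see \cite[Section 2.1]{Mi}). Our main result is that Ershov's theorem holds for $\Fsr$.

\begin{theorem}
\label{main theorem}
Let $G$ be a finitely generated group that has a homomorphism with dense image to a generalized Golod--Shafarevich pro-$p$ group. (For instance, $G$ may be any Golod--Shafarevich group.) Then $G$ has an infinite quotient that is a residually finite $p$-group with property $\Fsr$.
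\end{theorem}

As far as we know, this is new even if one only asks for fixed points in all the spaces $L^q$, $1<q<\infty$. The quotients in \cite{Er11} come from Kac--Moody--Steinberg groups, whose property (T) is proved by bounding angles between finite subgroups. Arguments of that kind need the ground field to be large in terms of the Banach space (see \cite[Section 2.1]{Mi}), while here the prime is dictated by $G$ and one quotient has to serve all spaces. We therefore use different quotients.

\subsection{Elementary groups as quotients}

For an ideal $J$ of a unital ring $A$, let $\EL_n(J)$ be the group generated by the elementary matrices $e_{ij}(a)$ with $a \in J$ and $i \neq j$.

\begin{definition}
\label{Golod algebra definition}
A just infinite Golod algebra is an infinite dimensional graded algebra $A = \F_p \oplus I$, with $I$ the ideal of positive degree, such that:
\begin{enumerate}
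\item $A$ is generated by finitely many elements of degree $1$.
\item Every square matrix with entries in $I$ is nilpotent.
\item Every non-zero two-sided ideal of $A$ contains a power of $I$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{structure theorem}
Let $G$ be as in theorem \ref{main theorem} and let $n \geq 3$. There is a just infinite Golod algebra $A = \F_p \oplus I$ such that the group $\Gamma = \EL_n(I)$ has the following properties:
\begin{enumerate}
\item A normal subgroup of $p$-power index in $G$ maps onto $\Gamma$.
\item $\Gamma$ has finite index in $\EL_n(A)$.
\item $G$ has an infinite quotient that is a residually finite $p$-group and is commensurable with $(\Gamma / Z(\Gamma))^m$ for some $m \geq 1$.
\end{enumerate}
\end{theorem}

The idea is to send the generators of a deep subgroup of $G$ to elementary matrices with free non-commuting entries, and to let the relators of the group define the algebra. This divides the total weight of the generators by $n(n-1)$ and multiplies that of the relators by $n^2$. Both losses are recovered by rescaling the weights, since the relators have no linear terms. We borrow the passage to deep subgroups and the rescaling of weights from \cite{Er11}. The return from the subgroup to $G$ adapts an argument of Jaikin-Zapirain from the same paper.

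To deduce theorem \ref{main theorem} we need $\Fsr$ for $\EL_n(A)$. Property (T) for $\EL_n(A)$ over finitely generated rings is due to Ershov and Jaikin-Zapirain \cite{EJ}. Mimura \cite{Mi} treated $L^q$ spaces for $n \geq 4$, and Oppenheim \cite{Op2} proved $\Fsr$ for commutative rings. Our algebras are not commutative, so we include a full proof of the auxiliary statement that we need. It follows the scheme of \cite{Op1,Op2,Mi}.

\subsection{Super-expanders}

\begin{definition}
A sequence of finite graphs $(V_t,E_t)$ of bounded degree with $\vert V_t \vert \rightarrow \infty$ is a super-expander if for every superreflexive space $B$ there is a constant $C$ such that
$$\sum_{v \in V_t} \Vert f(v) \Vert^2 \leq C \sum_{\lbrace u,v \rbrace \in E_t} \Vert f(u) - f(v) \Vert^2$$
for every $t$ and every $f : V_t \rightarrow B$ of mean zero.
\end{definition}

The first super-expanders were built by Lafforgue \cite{Laf} and by Mendel and Naor \cite{MN}. We show that the Golod--Shafarevich inequality alone produces them.

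\begin{corollary}
\label{expander corollary}
Let $P$ be a generalized Golod--Shafarevich pro-$p$ group with a finite topological generating set $S$. There is a descending chain of open normal subgroups $P_t$ of $P$ such that the Cayley graphs of the groups $P/P_t$ with respect to $S$ form a super-expander.
\end{corollary}

An application to class field towers is given in the last section.

\medskip
\noindent\textbf{Structure of this paper.} Section 2 collects the background. In section 3 we construct the algebra $A$ and the map onto $\Gamma$. In section 4 we study the subgroups of $\Gamma$ and finish the proof of theorem \ref{structure theorem}. Section 5 contains the estimates in Banach spaces. In section 6 we deduce theorem \ref{main theorem} and its applications. The appendix gives the argument of Mimura that is used in section 5.

\section{Background}
\label{background section}

\subsection{Weighted presentations}

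Let $Y$ be a finite set. A weight function $w$ on the power series algebra $\F_p \langle\!\langle Y \rangle\!\rangle$ is given by numbers $w(y) \in (0,1)$, $y \in Y$. The weight of a monomial is the product of the weights of its letters, and the weight of a series is the largest weight of a monomial that occurs in it. For a countable set $\cS$ we write $w(\cS) = \sum_{f \in \cS} w(f)$. We use the following form of the Golod--Shafarevich theorem.

\begin{theorem}[{\cite[Theorem 2.1 and the proof of Lemma 2.4]{Er11}}]
\label{GS inequality}
If $w(Y) - w(\cS) > 1$, then the closed ideal generated by $\cS$ has infinite codimension in $\F_p \langle\!\langle Y \rangle\!\rangle$.
\end{theorem}

Let $F=F(X)$ be the free pro-$p$ group on a finite set $X$. Embed it in the power series algebra on variables $u_x$ by $x \mapsto 1+u_x$. A weight function on $(F,X)$ is a function $W(f) = w(f-1)$, with $w$ as above. It satisfies $W([f,g]) \leq W(f)W(g)$, and for every $\delta>0$ the set $\lbrace f : W(f) \leq \delta \rbrace$ is an open subgroup.

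A weighted presentation $(X,\cR,W)$ is a pro-$p$ presentation together with a weight function. A pro-$p$ group is generalized Golod--Shafarevich if it has a weighted presentation with $W(X) - W(\cR) > 1$.

\begin{proposition}[Ershov]
\label{index p proposition}
Let $(X,\cR,W)$ be a weighted presentation, let $N$ be the closed normal closure of $\cR$ in $F=F(X)$, and let $F' \supseteq N$ be an open subgroup of index $p$. Put
$$\tau = \min \lbrace W(f) : f \in F \setminus F' \rbrace, \qquad h = 1 + \tau + \dots + \tau^{p-1}.$$
Then $F'/N$ has a weighted presentation $(X',\cR',W\vert_{F'})$, where $X'$ is a free basis of $F'$, such that
$$W(X') - 1 = h(W(X)-1), \qquad W(\cR') \leq h W(\cR).$$
\end{proposition}

\begin{proof}
The minimum $\tau$ is attained at some $x \in X$. By \cite[Lemmas 3.3--3.5]{Er11}, we may change the other generators, without changing $W$ or their weights, so that they lie in $F'$. By the same lemmas, $F'$ is then free on the set $X'$ consisting of $x^p$ and the commutators $[y,x,\dots,x]$ with $y \in X \setminus \lbrace x \rbrace$ and $0 \leq i <p$ copies of $x$, and $W\vert_{F'}$ is a weight function on $(F',X')$. These elements have weights $\tau^p$ and $W(y)\tau^i$, which gives the first formula. For $\cR'$ take the commutators $[r,x,\dots,x]$ with $r \in \cR$ and $0 \leq i<p$ copies of $x$.
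\end{proof}

\subsection{Actions on Banach spaces}

All Banach spaces are real. A space $B$ is uniformly convex if for every $\varepsilon>0$ there is $\delta_B(\varepsilon)>0$ such that $\Vert (u+v)/2 \Vert \leq 1 - \delta_B(\varepsilon)$ whenever $\Vert u \Vert, \Vert v \Vert \leq 1$ and $\Vert u-v \Vert > \varepsilon$. It is superreflexive if it has an equivalent uniformly convex norm. We use the following standard facts.
\begin{enumerate}
\item An isometric representation on a superreflexive space preserves an equivalent uniformly convex norm \cite[Proposition 2.3]{BFGM}. So it suffices to check $\Fsr$ on uniformly convex spaces.
\item An isometric action on a uniformly convex space with a bounded orbit fixes the circumcenter of that orbit.
\item Property $\Fsr$ passes to quotients and to finite direct products. It passes to finite index overgroups, by averaging a finite orbit, and to finite index subgroups, by inducing the action to a finite $\ell^2$ sum.
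\end{enumerate}

For a finite group $K$ of affine isometries, put $P_K \xi = \frac{1}{\vert K \vert}\sum_{k \in K} k\xi$. This is a $1$-Lipschitz affine projection onto the fixed points of $K$, and
$$\Vert \xi - P_K \xi \Vert \leq \max_{k \in K} \Vert k\xi - \xi \Vert \leq 2 \Vert \xi - P_K \xi \Vert .$$

Let $B$ be uniformly convex and put $\delta(\varepsilon) = \delta_B(\varepsilon)/2$. If $Q$ is a linear projection of norm at most $1$ on a subspace of $B$, and $v$ is a unit vector of this subspace, then
\begin{equation}
\label{convexity}
\Vert Qv \Vert \geq 1 - \delta(\varepsilon) \quad \Longrightarrow \quad \Vert v - Qv \Vert \leq \varepsilon .
\end{equation}
Indeed, $\Vert (v+Qv)/2 \Vert \geq \Vert Q(v+Qv)/2 \Vert = \Vert Qv \Vert$.

\subsection{Elementary matrices}

For matrices we write $[g,h] = ghg^{-1}h^{-1}$. For distinct $i,j,k$ we have
\begin{equation}
\label{Steinberg}
[e_{ij}(a), e_{jk}(b)] = e_{ik}(ab),
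\end{equation}
while $e_{ij}(a)$ and $e_{kl}(b)$ commute if $j \neq k$ and $i \neq l$. Let $n \geq 3$. By \eqref{Steinberg}, the group $\EL_n(A)$ is perfect, and it is finitely generated if $A$ is. If $A = \F_p \oplus I$ is graded and generated by elements $y_1,\dots,y_q$ of degree $1$, then $\EL_n(I)$ is generated by the matrices $e_{ij}(y_b)$.

\section{From Golod--Shafarevich groups to elementary groups}

Throughout sections 3 and 4, $G$ is a finitely generated group, $P$ is a generalized Golod--Shafarevich pro-$p$ group, $\iota : G \rightarrow P$ is a homomorphism with dense image, and $n \geq 3$.

\subsection{Presentations of deep subgroups}

For a weighted presentation $(X,\cR,W)$, let $V$ be the Frattini quotient of the group that it defines. Thus $V$ is the quotient of $\F_p^X$ by the linear parts of the series $r-1$, $r \in \cR$.

\begin{lemma}
\label{basis lemma}
There is a subset $X_0 \subseteq X$ that maps bijectively to a basis of $V$, such that:
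\begin{enumerate}
\item Every $x \in X$ is equal in $V$ to a linear combination of elements of $X_0$ of weight at most $W(x)$.
\item $W(X_0) \geq W(X) - W(\cR)$.
\end{enumerate}
\end{lemma}

\begin{proof}
List $X$ in non-decreasing order of weight. Let $X_0$ consist of the elements whose image in $V$ is not in the span of the images of their predecessors. The first assertion is then clear.

Fix $s>0$, and let $V_s$ be the quotient of $V$ by the generators of weight at most $s$. Its dimension is the number of elements of $X_0$ of weight greater than $s$. A relator of weight at most $s$ has its linear part supported on generators of weight at most $s$, so it imposes no condition in $V_s$. Hence
$$\# \lbrace x \in X_0 : W(x)>s \rbrace \geq \# \lbrace x \in X : W(x)>s \rbrace - \# \lbrace r \in \cR : W(r)>s \rbrace .$$
Integrating over $s$ gives the second assertion.
\end{proof}

\begin{lemma}
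\label{deep subgroup lemma}
There is a constant $C$ such that, for arbitrarily large $D$, there are an open normal subgroup $K$ of $P$ and a weighted presentation $(X,\cR,W)$ of a quotient $K'$ of $K$ with the following properties:
\begin{enumerate}
\item $W(X) - W(\cR) \geq D$ and $W(\cR) \leq CD$.
\item The image of $H = \iota^{-1}(K)$ in $K'$ is the abstract subgroup generated by the image of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a weighted presentation $(X,\cR,W)$ of $P$ such that $\Delta = W(X) - W(\cR) - 1 > 0$, and put $\beta = W(\cR)$. \\
\textbf{Step 1:} We pass to the Frattini subgroup. Let $X_0$ be as in lemma \ref{basis lemma}, and let $\chi_x : F(X) \rightarrow \F_p$, $x \in X_0$, be the homomorphisms given by the dual basis of $V$.

Suppose that $\chi_x(f) \neq 0$. Then $f-1$ has a linear term $u_y$ with $\chi_x(y) \neq 0$, so $W(f) \geq W(y) \geq W(x)$ by lemma \ref{basis lemma}. Also, $x$ lies in the kernel of $\chi_{x'}$ for every $x' \neq x$. Therefore, if we intersect the kernels of the $\chi_x$ one after another, then proposition \ref{index p proposition} applies at the step $x$ with $\tau = W(x)$.

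We arrive at a weighted presentation of the Frattini subgroup of $P$. In it, $W(X)-1$ has been multiplied by a factor
$$h \geq \prod_{x \in X_0} (1+W(x)) \geq 1 + W(X_0) > 2,$$
and $W(\cR)$ by at most the same factor. In particular the inequality $W(X)-W(\cR)>1$ persists. Iterating, we obtain open normal subgroups $K$ with weighted presentations, again denoted $(X,\cR,W)$, such that
$$W(X) - W(\cR) \geq 1 + h\Delta, \qquad W(\cR) \leq h\beta,$$
with $h$ as large as we wish. \\
\textbf{Step 2:} The group $H$ is finitely generated and $\iota(H)$ is dense in $K$. Let $g_1,\dots,g_l \in F(X)$ be lifts of generators of $\iota(H)$, and let $\delta = 1/(l+\vert X \vert)$. By density, there are abstract words $v_i$ in $X$ with $W(g_i v_i^{-1}) \leq \delta$. Likewise, for $x \in X$ there is a lift $g_x$ of an element of $\iota(H)$ with $W(x g_x^{-1}) \leq \delta$.

Add the elements $g_i v_i^{-1}$ and $x g_x^{-1}$ to $\cR$. The second property holds in the resulting quotient $K'$. The added relators have total weight at most $1$, so the first property holds with $D = h\Delta$ and $C = (\beta+1)/\Delta$.
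\end{proof}

\subsection{The algebra}

For a graded algebra $A = \F_p \oplus I$, let $\widehat{A} = \varprojlim A/I^t$.

\begin{proposition}
\label{map proposition}
There are an open normal subgroup $K$ of $P$, a just infinite Golod algebra $A = \F_p \oplus I$ and a continuous homomorphism $\psi : K \rightarrow \GL_n(\widehat{A})$ such that $\psi \circ \iota$ maps $H = \iota^{-1}(K)$ onto $\EL_n(I)$.
\end{proposition}

\begin{proof}
Put $k = n(n-1)$. Apply lemma \ref{deep subgroup lemma} with
$$D > \max \lbrace 8k, \ 64 n^2 k^2 C \rbrace ,$$
and take $X_0 \subseteq X$ as in lemma \ref{basis lemma}, so that $W(X_0) \geq D$. \\
\textbf{Step 1: matrices over a free algebra.} List $X_0$ in non-increasing order of weight and cut the list into consecutive blocks $X_1,\dots,X_q$ of size $k$, leaving fewer than $k$ elements at the end. Let $Y = \lbrace y_1,\dots,y_q \rbrace$ be new variables. Define a weight function $w_0$ by letting $w_0(y_b)$ be the smallest weight in $X_b$. Every element that comes after $X_b$ in the list has weight at most $w_0(y_b)$, and $W(X_1) \leq k$. Hence
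\begin{equation}
\label{generator weight}
k \, w_0(Y) \geq W(X_0) - W(X_1) \geq D-k .
\end{equation}

Define $\psi$ on $X$ as follows. It maps the block $X_b$ bijectively onto the $k$ matrices $e_{ij}(y_b)$, and it maps the remaining elements of $X_0$ to $1$. For $x \in X \setminus X_0$, write $x = \sum_{x' \in X_0} c_{x'} x'$ in $V$, with integers $0 \leq c_{x'} <p$, and put $\psi(x) = \prod \psi(x')^{c_{x'}}$ in any order.

The matrices over $\F_p \langle\!\langle Y \rangle\!\rangle$ with constant term $1$ form a pro-$p$ group, so $\psi$ extends continuously to $F(X)$. It has two properties.
\begin{enumerate}
\item For $f \in F(X)$, every entry of $\psi(f)-1$ has $w_0$-weight at most $W(f)$. For $f \in X$ this follows from the construction and lemma \ref{basis lemma}. The general case follows by substituting $\psi(x)-1$ for $u_x$ in the series $f-1$.
\item For $r \in \cR$, the entries of $\psi(r)-1$ have no terms of degree less than $2$. Indeed, the degree one part of $\psi(f)$ is a continuous homomorphism of $f$, and by construction it factors through $V$.
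\end{enumerate}
\textbf{Step 2: the relations.} Put $\theta = 4k/D < \frac{1}{2}$, and let $w$ be the weight function with $w(y_b) = \theta w_0(y_b)$. By \eqref{generator weight},
$$w(Y) \geq 4 - \theta > 3.$$
Let $\cS_1$ be the set of all homogeneous components of all entries of the matrices $\psi(r)-1$, $r \in \cR$. A component of degree $d$ has $w$-weight at most $\theta^d W(r)$, and only degrees $d \geq 2$ occur. Therefore
$$w(\cS_1) \leq n^2 W(\cR) \sum_{d \geq 2} \theta^d \leq 2 n^2 \theta^2 CD = \frac{32 n^2 k^2 C}{D} < \frac{1}{2}.$$

Next we use Golod's device \cite{Go}. Enumerate the square matrices $M_1, M_2,\dots$ whose entries are polynomials in $Y$ without constant term. If $M_i$ has size $n_i$, then the homogeneous components of the entries of $M_i^{d}$ have total $w$-weight at most $2 n_i^2 \theta^d$. Choose exponents $d_i$ with $\sum_i 2n_i^2 \theta^{d_i} < \frac{1}{2}$, and let $\cS_2$ be the set of homogeneous components of the entries of the matrices $M_i^{d_i}$.

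Now $w(Y) - w(\cS_1 \cup \cS_2) > 2$. By theorem \ref{GS inequality}, the homogeneous ideal generated by $\cS_1 \cup \cS_2$ has infinite codimension in $\F_p \langle Y \rangle$. \\
\textbf{Step 3: a just infinite quotient.} A homogeneous ideal has finite codimension exactly when it contains the finitely many words of some length. So by Zorn's lemma, $\cS_1 \cup \cS_2$ lies in an ideal that is maximal among the homogeneous ideals of infinite codimension. Let $A = \F_p \oplus I$ be the quotient. The first two conditions of definition \ref{Golod algebra definition} hold.

Let $J$ be a non-zero ideal of $A$. The top degree components of its elements span a non-zero homogeneous ideal. By maximality, this ideal contains all homogeneous elements of degree at least $s$, for some $s$. Hence $A/J$ is spanned by elements of degree less than $s$. The image of $I$ in $A/J$ is thus a finite dimensional nil algebra, so it is nilpotent. This is the third condition.

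Over $\widehat{A}$ we have $\psi(r)=1$ for all $r \in \cR$, so $\psi$ defines a continuous homomorphism on $K'$, and hence on $K$. By lemma \ref{deep subgroup lemma}, the image of $H$ is the abstract group generated by $\psi(X)$. This is the group generated by the matrices $e_{ij}(y_b)$, which is $\EL_n(I)$.
\end{proof}

\section{Subgroups of elementary groups over Golod algebras}

In this section $A = \F_p \oplus I$ is a just infinite Golod algebra and $\Gamma = \EL_n(I)$. The two lemmas below are instances of the familiar description of subgroups normalized by relative elementary groups (see \cite{Bak,Va}). We give direct proofs for our algebras.

We begin with three observations. The elements of $1+I$ are invertible. The group $\Gamma$ is a $p$-group, since $(1+M)^{p^s} = 1 + M^{p^s}$ and matrices over $I$ are nilpotent. Finally, if $a \neq 0$, then $AaA$ contains a power of $I$, and no power of $I$ is zero. Hence
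\begin{equation}
\label{prime}
I^s a I^s \neq 0 \quad \text{for all } s \geq 1 \text{ and } 0 \neq a \in A.
\end{equation}

\subsection{Finite index}

\begin{lemma}
\label{finite index lemma}
For every $t \geq 1$, the group $\EL_n(I^t)$ has finite index in $\EL_n(A)$.
\end{lemma}

\begin{proof}
Let $J \subseteq I$ be an ideal. By Gaussian elimination, a matrix congruent to $1$ modulo $J$ is a product $\ell d u$. Here $d$ is diagonal with entries in $1+J$, and each of $\ell,u$ is a product of at most $n^2$ elementary matrices with entries in $J$. Every element of $\EL_n(A)$ is the product of an element of $\operatorname{SL}_n(\F_p)$ and a matrix congruent to $1$ modulo $I$. So there is a number $\nu$ such that every element of $\EL_n(A)$ is a product of one invertible diagonal matrix and at most $\nu$ elementary matrices.

Invertible diagonal matrices normalize $\EL_n(J)$. Conjugation by an elementary matrix $e_{kl}(r)$ takes $\EL_n(J^2)$ into $\EL_n(J)$. To see this, note that if $(k,l) \neq (j,i)$ and $a \in J$, then the conjugate of $e_{ij}(a)$ lies in $\EL_n(J)$ by the commutator relations. If $(k,l) = (j,i)$, write $e_{ij}(bc) = [e_{im}(b), e_{mj}(c)]$ with $b,c \in J$ and apply the previous case to both entries.

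Put $s = 2^\nu t$, and let $L$ be the normal closure of $\EL_n(I^s)$ in $\EL_n(A)$. We have shown that $L \subseteq \EL_n(I^t)$. The matrices of $\EL_n(A)$ that are congruent to $1$ modulo $I^s$ form a subgroup of finite index. Each of them is equal modulo $L$ to a diagonal matrix $d$ with entries $d_i \in 1+I^s$, and
$$[d, e_{ij}(r)] = e_{ij}(d_i r d_j^{-1} - r) \in L \qquad (r \in A).$$
So the center of $\EL_n(A)/L$ has finite index. By Schur's theorem, the commutator subgroup of $\EL_n(A)/L$ is finite. Since this group is perfect, it is finite.
\end{proof}

\subsection{Normal subgroups}

\begin{lemma}
\label{normal subgroup lemma}
Every non-central normal subgroup $N$ of $\Gamma$ has finite index.
\end{lemma}

\begin{proof}
Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis columns, and let $g \in N$ be non-central. \\
\textbf{Step 1:} We show that $N$ contains a non-trivial elementary matrix. If $g$ is diagonal, its commutator with a suitable generator $e_{ij}(r)$ of $\Gamma$ is one. So assume that $g_{jk} \neq 0$ for some $j \neq k$. Choose $l \notin \lbrace j,k \rbrace$, and by \eqref{prime} choose $r,s \in I$ with $r g_{jk} s \neq 0$. Put
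$$\alpha = e_{kj}(r), \qquad \gamma = g \, e_{kl}(s) \, g^{-1}.$$
Since $e_{kj}(r)$ and $e_{kl}(s)$ commute, we have $[\alpha,\gamma] \in N$. This element is non-trivial, because $(g^{-1})_{ll}$ is invertible and
$$(\alpha-1)(\gamma-1)\epsilon_l = \epsilon_k \, r g_{jk} s \, (g^{-1})_{ll} \neq 0, \qquad (\gamma-1)(\alpha-1)\epsilon_l = 0.$$
Let $c = -((g^{-1})_{ll})^{-1} (g^{-1})_{lk} \in I$. Both $\alpha$ and $\gamma$ fix the column $\epsilon_k + \epsilon_l c = e_{lk}(c)\epsilon_k$. Conjugating $[\alpha,\gamma]$ by $e_{lk}(-c)$, we obtain $1 \neq h \in N$ with $h\epsilon_k = \epsilon_k$.

We claim that $N$ contains a matrix $1+\epsilon_k v$, where $v$ is a non-zero row with $v_k=0$. If all the rows of $h^{-1}-1$ other than the $k$-th vanish, take $h^{-1}$. Otherwise, let $i \neq k$ be the index of a non-zero row, and take
$$[h, e_{ki}(r')] = 1 + \epsilon_k \, r' \, \epsilon_i^T (h^{-1}-1)$$
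for a suitable $r' \in I$, which exists by \eqref{prime}.

Now choose $i$ with $v_i \neq 0$, an index $m \notin \lbrace i,k \rbrace$, and $r'' \in I$ with $v_i r'' \neq 0$. Then
$$[1+\epsilon_k v, \, e_{im}(r'')] = e_{km}(v_i r'')$$
is a non-trivial elementary matrix in $N$. \\
\textbf{Step 2:} Let $N_{ij} = \lbrace a \in A : e_{ij}(a) \in N \rbrace$, which is an additive group. For distinct $i,j,k$, the relation \eqref{Steinberg} gives $I N_{jk} \subseteq N_{ik}$ and $N_{ij} I \subseteq N_{ik}$. Take $0 \neq a \in N_{km}$. Moving each of the two indices to a third index and back, we get $I^2 a I^2 \subseteq N_{km}$. This ideal is non-zero by \eqref{prime}, so it contains some $I^t$. Every pair of indices is reached from $(k,m)$ in at most three moves. Thus $N \supseteq \EL_n(I^{t+3})$, and lemma \ref{finite index lemma} applies.
\end{proof}

\subsection{Proof of theorem \ref{structure theorem}}
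\label{quotient subsection}

Take $K$, $H$, $A$ and $\psi$ from proposition \ref{map proposition}. The first assertion of the theorem is part of that proposition, and the second is lemma \ref{finite index lemma}. We prove the third.

Put $\overline{\Gamma} = \Gamma / Z(\Gamma)$. By \eqref{Steinberg} and \eqref{prime}, the group $e_{12}(I)$ embeds in $\overline{\Gamma}$, so $\overline{\Gamma}$ is infinite. By lemma \ref{normal subgroup lemma}, all its proper quotients are finite. Its finite index subgroups are finitely generated torsion groups, so they have finite abelianization. Consequently, the commutator of two finite index normal subgroups of $\overline{\Gamma}$ has finite index.

Let $N_1$ be the kernel of $H \rightarrow \overline{\Gamma}$, and let $N_1,\dots,N_m$ be its distinct conjugates in $G$. They are normal in $H$, and $H/N_i \cong \overline{\Gamma}$. Define
$$Q = G / (N_1 \cap \dots \cap N_m).$$
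This is an infinite $p$-group.

For $j \neq i$ we have $N_j \not\subseteq N_i$, since otherwise $H/N_i$ would be an infinite proper quotient of $H/N_j$. So the image of $N_j$ in $H/N_i$ has finite index. If $m \geq 2$, an iterated commutator of the groups $N_j$, $j \neq i$, lies in $\bigcap_{j \neq i} N_j$ and still has an image of finite index in $H/N_i$. Hence the image of $H$ in $\prod_i H/N_i$ contains a finite index subgroup of each factor. This shows that $Q$ is commensurable with $\overline{\Gamma}^m$.

It remains to show that $Q$ is residually finite. Let $\Gamma_t$ be the image of $\Gamma$ in $\GL_n(A/I^t)$. By density it is also the image of $K$. Let $K_t \leq K$ be the preimage of the center of $\Gamma_t$, and put
$$P_t = \bigcap_{g \in P} g K_t g^{-1}.$$
The groups $P_t$ form a descending chain of open normal subgroups of $P$. Since $\bigcap_t I^t = 0$, we have $\bigcap_t \iota^{-1}(K_t) = N_1$. Since $P = \iota(G) K$, it follows that
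\begin{equation}
\label{chain}
\bigcap_t \iota^{-1}(P_t) = N_1 \cap \dots \cap N_m .
\end{equation}
So the groups $P/P_t$ are finite quotients of $Q$ that separate its elements. \qed

\section{Fixed points for elementary groups}

In this section $A$ is any finitely generated unital $\F_p$-algebra and $n \geq 3$. Our goal is the following auxiliary statement.

\begin{proposition}
\label{fixed point proposition}
The group $\EL_n(A)$ has property $\Fsr$.
\end{proposition}

Fix a uniformly convex space $B$. The constants $\rho$, $C_1$ and $\sigma$ below depend only on $p$ and on the function $\delta_B$, so they are also valid for closed subspaces of $B$.

\subsection{Tensors of rank one}

In a non-commutative algebra, an element of degree $2d$ need not be a sum of boundedly many products of two elements of degree $d$. The next lemma makes up for this.

\begin{lemma}
\label{rank one lemma}
There is a constant $C_1$ with the following property. Let $U,M$ be finite dimensional vector spaces over $\F_p$, and let the additive group $U \otimes M$ act on $B$ by affine isometries. Then for every $\xi \in B$,
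$$\max_{z \in U \otimes M} \Vert z \cdot \xi - \xi \Vert \leq C_1 \max_{u \in U, \, m \in M} \Vert (u \otimes m) \cdot \xi - \xi \Vert .$$
\end{lemma}

\begin{proof}
The group is finite, so we may assume that the action is linear. Let $\kappa$ be the maximum on the right. For a subspace $L \leq U$, write $P_L$ for $P_{L \otimes M}$. These projections have norm at most $1$ and satisfy $P_L P_{L'} = P_{L+L'}$.

For linearly independent $u,v \in U$, put
$$T_{u,v} = \frac{1}{p} \sum_{c \in \F_p} P_{\langle v+cu \rangle}.$$
This operator preserves $\ker P_{\langle u \rangle}$. We claim that its norm on this kernel is at most $\rho = 1 - \delta(1/3)/p$. Otherwise, there is a unit vector $\eta$ in the kernel with $\Vert P_{\langle v+cu \rangle} \eta \Vert \geq 1 - \delta(1/3)$ for all $c$. By \eqref{convexity}, we then have $\Vert \eta - P_{\langle v \rangle} P_{\langle v+u \rangle} \eta \Vert \leq 2/3$. But $P_{\langle v \rangle} P_{\langle v+u \rangle} \eta = P_{\langle v \rangle} P_{\langle u \rangle} \eta = 0$, a contradiction.

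Let $S_j$ be the average of $P_L$ over all subspaces $L$ of dimension $j$, so that $S_0 = 1$ and $S_{\dim U} = P_U$. Choose uniformly at random a subspace $L'$ of dimension $j+1$, then a non-zero vector $u \in L'$, and then a complement $L$ of $\langle u \rangle$ in $L'$. By symmetry, $L$ is uniformly distributed.

Given $L'$ and $u$, fix a basis $u,v_1,\dots,v_j$ of $L'$. The complements are exactly the spaces $\langle v_1+c_1u,\dots,v_j+c_ju \rangle$ with $c_i \in \F_p$. Thus the conditional expectation of $P_L - P_{L'} = P_L(1-P_{\langle u \rangle})$ is
$$T_{u,v_1} \cdots T_{u,v_j} (1-P_{\langle u \rangle}).$$
Since $\Vert \xi - P_{\langle u \rangle} \xi \Vert \leq \kappa$, we get $\Vert S_j \xi - S_{j+1} \xi \Vert \leq \rho^j \kappa$. Summing over $j$ gives $\Vert \xi - P_U \xi \Vert \leq \kappa/(1-\rho)$, so we may take $C_1 = 2/(1-\rho)$.
\end{proof}

Fix a finite generating set of $A$, and let $A_{\leq d}$ be the span of the products of at most $d$ generators, including $1$. Put $K_{ij}^d = e_{ij}(A_{\leq d})$, which is a finite group. For an affine isometric action, write
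$$P_{ij}^d = P_{K_{ij}^d}, \qquad m_{ij}^d(\xi) = \max_{g \in K_{ij}^d} \Vert g\xi - \xi \Vert .$$
We call $d$ the level of $P_{ij}^d$.

The multiplication map $A_{\leq a} \otimes A_{\leq b} \rightarrow A_{\leq a+b}$ is onto, and by \eqref{Steinberg} a rank one tensor gives a single commutator. So lemma \ref{rank one lemma} yields, for distinct $i,j,k$,
\begin{equation}
\label{product inequality}
m_{ik}^{a+b}(\xi) \leq 2C_1 \left( m_{ij}^a(\xi) + m_{jk}^b(\xi) \right).
\end{equation}
This holds for every affine isometric action of a group containing $K_{ij}^a$ and $K_{jk}^b$.

\subsection{Averaging in Heisenberg groups}

The next lemma is a non-commutative version of the estimates in \cite{Op1,Op2}, which go back to Lafforgue \cite{Laf}.

\begin{lemma}
\label{Heisenberg lemma}
There is a constant $\sigma<1$ with the following property. Let $i,j,k$ be distinct, let $a,b,c \geq 0$ with $c<a+b$, and put $\lambda = \min \lbrace a,b,c,a+b-c \rbrace$. In every isometric linear representation on $B$ of the group $K_{ij}^a K_{jk}^b K_{ik}^{a+b}$, both
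$$P_{ij}^a P_{jk}^b (P_{ik}^c - P_{ik}^{c+1}) \quad \text{and} \quad P_{jk}^b P_{ij}^a (P_{ik}^c - P_{ik}^{c+1})$$
have norm at most $2\sigma^\lambda$.
\end{lemma}

\begin{proof}
We treat the first operator. The second is symmetric, as is \eqref{product inequality}.

The projection $P_{ik}^c - P_{ik}^{c+1}$ has norm at most $2$ and commutes with the group, since $K_{ik}^{a+b}$ is central. We work on its range $B'$. There $K_{ik}^c$ acts trivially and $P_{ik}^{c+1} = 0$. In particular, $K_{ij}^s$ and $K_{jk}^{s'}$ commute on $B'$ whenever $s+s' \leq c$.

Put $t_0 = \max \lbrace 0,c-b \rbrace$ and $t_1 = \min \lbrace a,c \rbrace$, so that $t_1 - t_0 = \lambda$. For $t_0 \leq t \leq t_1$, the operator $Q_t = P_{ij}^t P_{jk}^{c-t}$ is a projection of norm at most $1$ on $B'$. Its range consists of the vectors fixed by both $K_{ij}^t$ and $K_{jk}^{c-t}$. Since $P_{jk}^{c-t-1}$ commutes with $P_{ij}^t$, induction on $t$ gives $Q_t Q_{t-1} \cdots Q_{t_0} = P_{ij}^t P_{jk}^{c-t_0}$. Hence, on $B'$,
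$$P_{ij}^a P_{jk}^b = P_{ij}^a \, Q_{t_1} \cdots Q_{t_0} \, P_{jk}^b .$$

Put $\varepsilon = 1/(5C_1)$ and $\sigma = 1 - \delta(\varepsilon)$. It suffices to show that $\Vert Q_{t+1} v \Vert \leq \sigma$ for every $t_0 \leq t<t_1$ and every unit vector $v$ in the range of $Q_t$. For such $v$ we have $Q_{t+1} v = P_{ij}^{t+1} v$ and $m_{jk}^{c-t}(v) = 0$. If $\Vert P_{ij}^{t+1} v \Vert > \sigma$, then $m_{ij}^{t+1}(v) \leq 2\varepsilon$ by \eqref{convexity}. Now \eqref{product inequality} gives
$$1 = \Vert v - P_{ik}^{c+1} v \Vert \leq m_{ik}^{c+1}(v) \leq 4C_1 \varepsilon < 1,$$
a contradiction.
\end{proof}

\subsection{Root subgroups}

\begin{lemma}
\label{root lemma}
In every affine isometric action of $\EL_n(A)$ on $B$, each group $e_{ij}(A)$ has a fixed point.
\end{lemma}

\begin{proof}
These groups are conjugate by signed permutation matrices, so it is enough to treat $e_{12}(A)$. Fix $\xi \in B$ and put $m(d) = \max_{i \neq j} m_{ij}^d(\xi)$. By \eqref{product inequality} we have $m(2d) \leq 4C_1 m(d)$. Since $m$ is non-decreasing, it grows at most polynomially.

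Following \cite{Op1}, we consider products of six averages:
\begin{align*}
T(a,c,b,b',c',a') &= P_{12}^a P_{13}^c P_{23}^b \, P_{21}^{b'} P_{31}^{c'} P_{32}^{a'}, \\
T'(a,c,b,b',c',a') &= P_{23}^b P_{13}^c P_{12}^a \, P_{32}^{a'} P_{31}^{c'} P_{21}^{b'} .
\end{align*}
We will show that the points $\xi_d = T(d,2d,d,d,2d,d)\,\xi$ converge. \\
\textbf{Step 1: two moves.} If $c \geq a+b$ and $c' \geq a'+b'$, then $T=T'$. Indeed, in this case the first three factors of either product give the average over the group $K_{12}^a K_{13}^c K_{23}^b$, and similarly for the last three.

Next, each of the four inner factors of $T$ or $T'$ has the form $P_{ik}$, and its two neighbours are $P_{ij}$ and $P_{jk}$ in some order. Suppose that its level is changed from $l$ to $l+1$, that its neighbours have levels $l_1,l_2$, and that all the levels are at most $3d$. Assume that $\lambda = \min \lbrace l_1,l_2,l,l_1+l_2-l \rbrace \geq 1$. We claim that the image of $\xi$ moves by at most
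\begin{equation}
\label{move bound}
18 \, \sigma^\lambda m(6d).
\end{equation}
To see this, let $\eta$ be the image of $\xi$ under the factors to the right of these three, so that $\Vert \eta - \xi \Vert \leq 6m(6d)$. The average $o$ of $\xi$ over the finite group $K_{ij}^{3d} K_{jk}^{3d} K_{ik}^{6d}$ satisfies $\Vert o - \xi \Vert \leq 3m(6d)$. With $o$ as origin, this group acts linearly. By lemma \ref{Heisenberg lemma}, the image of $\eta$ under the three factors changes by at most $2\sigma^\lambda \Vert \eta - o \Vert$. The factors further to the left are $1$-Lipschitz, and the claim follows. \\
\textbf{Step 2: from $\xi_d$ to $\xi_{d+1}$.} Let $d \geq 2$. Starting from $T(d,2d,d,d,2d,d)$, change the levels one unit at a time as follows.
\begin{center}
\begin{tabular}{c|c|c}
product & change & levels of the neighbours \\ \hline
$T$ & $b : d \rightarrow 2d$ & $2d, \ d$ \\
$T$ & $c : 2d \rightarrow 2d+2$ & $d, \ 2d$ \\
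$T$ & $b : 2d \rightarrow d+1$ & $2d+2, \ d$ \\
$T$ & $b' : d \rightarrow 2d$ & $d+1, \ 2d$ \\
$T$ & $c' : 2d \rightarrow 2d+2$ & $2d, \ d$ \\
$T$ & $b' : 2d \rightarrow d+1$ & $d+1, \ 2d+2$ \\
$T'$ & $a : d \rightarrow d+1$ & $2d+2, \ d$ \\
$T'$ & $a' : d \rightarrow d+1$ & $d+1, \ 2d+2$
\end{tabular}
\end{center}
After the sixth line and after the last line, we have $c \geq a+b$ and $c' \geq a'+b'$, so $T=T'$ there. The final product is the one that defines $\xi_{d+1}$. There are $4d+4 \leq 6d$ unit changes, each with $\lambda \geq d-1$. By \eqref{move bound},
$$\Vert \xi_{d+1} - \xi_d \Vert \leq 108 \, d \, \sigma^{d-1} m(6d).$$
The right side is summable, so $(\xi_d)$ converges. Since $\xi_d$ is fixed by $K_{12}^d$, the limit is fixed by $e_{12}(A)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{fixed point proposition}]
The groups $\prod_{i<n} e_{in}(A)$ and $\prod_{j<n} e_{nj}(A)$ are each a product of $n-1$ root subgroups. By lemma \ref{root lemma}, in every affine isometric action of $\EL_n(A)$ on a uniformly convex space, each of them has bounded orbits, and hence a fixed point. The proposition now follows from Mimura's theorem, which is proposition \ref{synthesis proposition} in the appendix.
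\end{proof}

\section{Proof of the main theorem and applications}

\subsection{Quotients with the fixed point property}

\begin{proof}[Proof of theorem \ref{main theorem}]
Apply theorem \ref{structure theorem} with $n=3$. By proposition \ref{fixed point proposition}, the group $\EL_3(A)$ has $\Fsr$. Hence so do its finite index subgroup $\Gamma$, the quotient $\overline{\Gamma} = \Gamma/Z(\Gamma)$ and the power $\overline{\Gamma}^m$. The infinite, residually finite $p$-group $Q$ of subsection \ref{quotient subsection} is a quotient of $G$ and is commensurable with $\overline{\Gamma}^m$. So it has $\Fsr$ as well.
\end{proof}

\begin{remark}
Theorem \ref{structure theorem} together with \cite{EJ} also gives a new proof of Ershov's theorem. It treats all primes alike, whereas the proof in \cite{Er11} needs a separate construction for $p<67$.
\end{remark}

\begin{remark}
We do not claim that the quotient $Q$ is itself Golod--Shafarevich. We leave open whether a Golod--Shafarevich group can have $\Fsr$, and whether theorem \ref{main theorem} extends to all Banach spaces of non-trivial type.
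\end{remark}

\subsection{Super-expanders}

\begin{proof}[Proof of corollary \ref{expander corollary}]
Let $G$ be the abstract subgroup of $P$ generated by $S$, and take $Q$ and $P_t$ as in subsection \ref{quotient subsection}, with $n=3$. By \eqref{chain}, the groups $P/P_t$ are quotients of $Q$. Their orders tend to infinity, because $Q$ is infinite.

The rest is the standard argument (see \cite[Theorem 1.3]{BFGM} and \cite[Theorem 2.4]{Mi}). Let $B$ be superreflexive, and let $\mathcal{B}$ be the $\ell^2$ sum over $t$ of the spaces of mean zero functions in $\ell^2(P/P_t;B)$. This space is superreflexive, and $Q$ acts on it by translations without non-zero invariant vectors. Since $Q$ has $\Fsr$, the map that sends $f \in \mathcal{B}$ to the cocycle $g \mapsto gf-f$ is a bijection onto the space of cocycles. That space is complete in the norm $(\sum_{s \in S} \Vert b(s) \Vert^2)^{1/2}$. The open mapping theorem gives a constant $C$ with
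$$\Vert f \Vert^2 \leq C \sum_{s \in S} \Vert sf - f \Vert^2 \qquad (f \in \mathcal{B}).$$
Restricting to each summand gives the required inequalities.
\end{proof}

\subsection{Class field towers}

Let $k$ be an imaginary quadratic field whose class group has $p$-rank $d \geq 5$, and let $P$ be the Galois group of its maximal unramified $p$-extension. By a theorem of Shafarevich, $P$ has a presentation with $d$ generators and at most $d+1$ relators, all of degree at least $2$ (see \cite{GS,Er12}). Since $d^2 > 4(d+1)$, the Golod--Shafarevich inequality holds with $t = 2/d$. Corollary \ref{expander corollary} gives the following.

\begin{corollary}
For every finite topological generating set $S$ of $P$, there is a tower $k \subset k_1 \subset k_2 \subset \cdots$ of finite unramified Galois $p$-extensions of $k$ such that the Cayley graphs of the groups $\operatorname{Gal}(k_t/k)$ with respect to $S$ form a super-expander.
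\end{corollary}

\appendix
\section{From rows and columns to a global fixed point}

The following is a special case of the synthesis theorem of Mimura \cite{Mi}, which builds on work of Shalom \cite{Sh}. We reproduce the argument in the form that we need.

\begin{proposition}
\label{synthesis proposition}
Let $A$ be a finitely generated unital $\F_p$-algebra, let $n \geq 3$, and put
$$\Lambda = \EL_n(A), \qquad M = \prod_{i<n} e_{in}(A), \qquad L = \prod_{j<n} e_{nj}(A).$$
Assume that in every affine isometric action of $\Lambda$ on a uniformly convex space, each of $M$ and $L$ has a fixed point. Then $\Lambda$ has $\Fsr$.
\end{proposition}

\begin{proof}
Suppose that $\Lambda$ acts on a uniformly convex space $B$ without a fixed point. Let $\mathcal{C}$ be the class of Banach spaces that satisfy the uniform convexity condition with the function $\delta_B$. It is closed under ultraproducts. Fix a finite generating set $S$ of $\Lambda$ consisting of elementary matrices, and put $\disp(\xi) = \max_{s \in S} \Vert s\xi - \xi \Vert$. Call an action on a space in $\mathcal{C}$ uniform if $\disp \geq 1$ everywhere. \\
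\textbf{Step 1:} Uniform actions exist. For every $k$ there is $\xi_k \in B$ such that $\disp \geq \disp(\xi_k)/2$ on the ball of radius $k \disp(\xi_k)$ about $\xi_k$. Otherwise we could repeatedly halve the displacement along a Cauchy sequence, whose limit would be a fixed point. Rescale so that $\disp(\xi_k)=2$, and take the ultralimit based at the points $\xi_k$. \\
\textbf{Step 2:} Let $D$ be the infimum of $\Vert \xi - \eta \Vert$ over all uniform actions, all $M$-fixed points $\xi$ and all $L$-fixed points $\eta$. It is finite by the assumption. By \eqref{Steinberg}, every element of $S$ is a product of at most four elements of $M \cup L$, so $\disp(\xi) \leq 8 \Vert \xi - \eta \Vert$ for such a pair. We may therefore take an ultralimit along a minimizing sequence. It is a uniform action, with a pair $(\xi,\eta)$ at distance exactly $D$. \\
\textbf{Step 3:} The group $N = \langle e_{ij}(A) : i,j<n \rangle$ normalizes $M$ and $L$. So for $h \in N$, the pair $(h\xi,h\eta)$ also attains $D$. The midpoints of the two pairs are again fixed by $M$ and by $L$ respectively, so they are at distance at least $D$. By strict convexity, $h\xi - h\eta = \xi - \eta$.

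The vector $h\xi - \xi = h\eta - \eta$ is thus invariant under the linear parts of $M$ and of $L$, which generate $\Lambda$. It follows that $h \mapsto h\xi - \xi$ is a homomorphism from $N$ to a real vector space. As $N$ is generated by elements of order $p$, this homomorphism is zero. So $N$ fixes $\xi$ and $\eta$. \\
\textbf{Step 4:} Now $\eta$ is fixed by $M' = \prod_{i>1} e_{i1}(A) \subseteq \langle N,L \rangle$, and $\xi$ is fixed by $L' = \prod_{j>1} e_{1j}(A) \subseteq \langle N,M \rangle$. The pair $(M',L')$ is conjugate to $(M,L)$ by a signed permutation matrix that exchanges $1$ and $n$. Hence $(\eta,\xi)$ attains the distance between the fixed sets of $M'$ and $L'$. The argument of step 3 shows that $N' = \langle e_{ij}(A) : i,j>1 \rangle$ fixes $\xi$ as well. Since $N$ and $N'$ generate $\Lambda$, we get $\disp(\xi)=0$. This contradicts uniformity.
\end{proof}

\end{document}
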